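# High-rate Reed–Muller codes: decoding random errors up to capacity for codegrees between $\sqrt m$ and $m$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reed–Muller codes achieve capacity on the binary symmetric channel when their rate is constant or very small. Much less is known when the rate tends to one. Abbe, Shpilka and Wigderson (2015) showed that high-rate codes of length $2^m$ with $K$ parity checks correct roughly $\sqrt K$ random errors, whereas Shannon's bound allows about $K/m$, and they left this gap open. We close the gap for the codes $\mathrm{RM}(m,m-r-1)$ with $\sqrt m\ll r\ll m$. These codes correct $(1-o(1))K/m$ random errors with vanishing block error probability, and hence achieve capacity. The proof is based on erasing random affine subspaces, which hides some errors completely and uses up only a small part of the redundancy. We show that the remaining errors can still be located up to a short list, and deduce first that almost all errors, and then that all errors, are determined by the syndrome. The result concerns maximum likelihood decoding and does not provide an efficient algorithm.

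## 1 Introduction

Whether Reed–Muller codes achieve Shannon capacity is a classical question in coding theory; see Abbe et al. (2023) for a survey. At constant rate the answer is positive for erasures (Kudekar et al., 2017) and for errors (Reeves and Pfister, 2024; Abbe and Sandon, 2023). It is also positive for both channels when the degree is at most a small multiple of the number of variables, so that the rate tends to zero (Abbe et al., 2015; Sberlo and Shpilka, 2020). At the opposite end, where the rate tends to one, capacity is known to be achieved for erasures (Abbe et al., 2015; Bhandari et al., 2022).

Consider now random errors at high rate. Decoding is then a sparse recovery problem over $\mathbb F_2$: a random set of points of $\mathbb F_2^m$ has to be identified from its $K$ moments of degree at most $r$, taken modulo two. For $r=o(m)$, counting shows that this is impossible for more than $(1+o(1))K/m$ points. Of the four cases studied by Abbe et al. (2015), this is the one in which they did not reach capacity. The available methods meet two obstacles:

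(i) The reduction from errors to erasures of Abbe et al. (2015) and Saptharishi et al. (2017) gives up half of the degree. For growing $r=o(m)$ it handles only $K^{1/2+o(1)}$ errors.

(ii) The proofs for constant rate use the restriction of the code to subspaces. At high rate, a hyperplane keeps half of the errors but at most a fraction $r/m$ of the parity checks. The restricted code is then far above capacity.

We will avoid both obstacles by discarding small subspaces instead of restricting to them. This shows that $(1-o(1))K/m$ random errors can be corrected whenever $\sqrt m\ll r\ll m$.

### 1.1 Setting and notation

Let $n=2^m$ and $K=\binom m{\le r}=\sum_{i\le r}\binom mi$. For $x\in\mathbb F_2^m$, let $\nu(x)\in G:=\mathbb F_2^K$ list the values at $x$ of all multilinear monomials of degree at most $r$. These vectors are the columns of a parity check matrix of $\mathrm{RM}(m,m-r-1)$, and we call $r$ the *codegree* of this code. Every affine bijection $\phi$ of $\mathbb F_2^m$ induces a linear bijection of $G$ that sends $\nu(x)$ to $\nu(\phi(x))$.

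The *syndrome* of a set or tuple $Z=(z_1,\dots,z_s)$ of error locations is
$$S(Z)=\nu(z_1)+\dots+\nu(z_s).$$
We write $S_d(Z)$ when monomials of degree at most $d$ are used instead. Unless stated otherwise, the $z_i$ are independent and uniform on $\mathbb F_2^m$. We write $\log$ for the binary logarithm and $h$ for the binary entropy function. Entropy, mutual information and relative entropy are measured in bits.

**Assumption 1.** *The pair $(m,r)$ runs through a sequence with $m\to\infty$, $r/\sqrt m\to\infty$ and $r/m\to0$.*

This assumption is in force throughout. Since $(m/r)^r\le K\le(em/r)^r$, it gives
$$\log K=(1+o(1))\,r\log\frac mr,\qquad r=o(\log K),\qquad \log K=o(m),\qquad \frac mr+\log m=o(r).\tag{1}$$

We fix $\varepsilon\in(0,1/2)$ and call an integer $s$ *admissible* if $K/(4m)\le s\le(1-\varepsilon/2)K/m$. The letter $C$ denotes constants that depend only on $\varepsilon$. Estimates are meant for large $m$ and hold uniformly over admissible $s$.

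### 1.2 Relation to other work

To our knowledge, the best earlier bound in our range comes from combining the reduction in (i) with the erasure theorem of Bhandari et al. (2022). We compare it with our result in Section 4.3. Affine symmetry and the posterior of a single bit also play a central role in Kudekar et al. (2017), Reeves and Pfister (2024) and Abbe and Sandon (2023). The later treatments in Pfister and Reeves (2025) and arXiv:2612.50946 still work with punctured codes below capacity, so (ii) applies to them as well.

Several of our tools are borrowed. Perturbing an inference problem slightly in order to decorrelate its posterior is the pinning technique of Montanari (2008) and Raghavendra and Tan (2012). We combine it with the transportation inequality of Marton (1986). The proof of Proposition 4 uses the leftover hash lemma of Impagliazzo et al. (1989). Lemma 3 adapts the observation of MacWilliams (1962) that weight-preserving linear maps permute coordinates. It also spends one degree to separate two points, as Abbe et al. (2015) do.

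### 1.3 Overview

Section 2 introduces erased subspaces and shows that the other errors can be located up to a short list. Section 3 uses these lists to recover all but an exponentially small fraction of the errors. Section 4 removes the remaining ambiguity and contains the main result, Theorem 2. We discuss its limitations in Section 5. All proofs are collected in the Appendix.

## 2 Erased subspaces

This section studies what a decoder can still learn after a few subspaces have been erased. We bound the cost of the erasure in Section 2.1, test for an error at a known location in Section 2.2, and treat unknown locations in Section 2.3.

### 2.1 The cost of an erasure

For $E\subseteq\mathbb F_2^m$, let $W(E)$ be the span of $\{\nu(x):x\in E\}$. *Erasing* $E$ means reducing the syndrome modulo $W(E)$. The result does not depend on the errors inside $E$. Put
$$b=\Big\lceil\frac mr\ln\frac{24}\varepsilon\Big\rceil .$$
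By (1) we have $b\to\infty$, $b=o(r)$ and $2^b=K^{o(1)}$.

**Definition 1.** *Let $e_1,e_2,e_3:\mathbb F_2^m\to\mathbb F_2^b$ be affine maps with zero sets $E_1,E_2,E_3$. The maps are* transversal *if $(e_1,e_2,e_3)$ maps onto $\mathbb F_2^{3b}$.*

Three independent uniform affine maps fail to be transversal with probability at most $2^{3b-m}$. For transversal maps,
$$\dim W(E_i)=\binom{m-b}{\le r}\le\big(e^{-br/m}+o(1)\big)K,$$
and therefore
$$\dim W(E_1\cup E_2\cup E_3)\le\varepsilon K/4.\tag{2}$$
An admissible number of errors thus stays below the counting bound after the erasure.

### 2.2 Detection of a single error

The first result says that the erasure hides very little outside the erased set.

**Proposition 1.** *Let $s$ be admissible, let $e_1,e_2,e_3$ be transversal, and put $E=E_1\cup E_2\cup E_3$. Let $P$ be the law of $S(Z)$ in $G/W(E)$. For every $x\notin E$,*
$$\alpha:=\sum_\sigma\min\{P(\sigma),P(\sigma+\nu(x))\}\le K^{-1/160}.$$

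The quantity $\alpha$ is the sum of the two error probabilities of the best test for an additional error at $x$. It will be important that the bound is far smaller than the density $2^{-b}$ of an erased subspace.

### 2.3 Short lists

Let $e=(e_1,e_2)$ be a pair of independent uniform affine maps $\mathbb F_2^m\to\mathbb F_2^b$, independent of $Z$. Write $E_e=E_1\cup E_2$.

**Definition 2.** *For given $s$ and $L\ge1$, the* list *of $\sigma\in G$ is*
$$\mathcal L_e(\sigma)=\Big\{y:\ \mathbb P\big[z_1=y\ \big|\ e,\ S(Z)\in\sigma+W(E_e)\big]\ge\frac1{sL}\Big\}.$$
*It is empty if the conditioning event has probability zero.*

The list has at most $sL$ elements and depends on $\sigma$ only modulo $W(E_e)$.

**Proposition 2.** *For admissible $s$ and every $L\ge1$,*
$$\mathbb P\big[z_1\notin E_e\cup\mathcal L_e(S(Z))\big]\le Cm\,(2^b/L)^{1/2}+K^{-1/400}.$$

A first consequence is that the syndrome retains almost all the entropy of the errors.

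**Proposition 3.** *Uniformly for $1\le k\le K/(2m)$, we have $H(S(z_1,\dots,z_k))\ge(1-o(1))km$.*

## 3 Recovery of almost all errors

The lists of Section 2 may contain many more false locations than true ones. We now show that almost all false locations can be excluded. The result is stated in Section 3.1, and Section 3.2 describes the argument.

### 3.1 Posterior copies

From now on let $s=\lfloor(1-\varepsilon)K/m\rfloor$. Given $Z$, let $Z'$ be uniform among all $s$-tuples with syndrome $S(Z)$. The pair $(Z,Z')$ is exchangeable. We write $Z'\setminus Z$ for the set of points that occur in $Z'$ but not in $Z$.

**Theorem 1.** *Under Assumption 1 there is $c>0$ such that $\mathbb E|Z'\setminus Z|\le2^{-cr}s$ for all large $m$.*

### 3.2 Deleting errors

Suppose that a false location $y\in Z'\setminus Z$ exists. It carries at most $m$ bits of information about $Z$. The errors are independent, so deleting a random fraction $\gamma$ of them leaves at most $(1-\gamma)m$ bits.

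On the other hand, $y$ is a true error of $Z'$, so it stays on the list for nearly all erasures that avoid it. By erasing subspaces through a few chosen errors of $Z$, we can delete these errors at little cost. The first lemma guarantees that such subspaces exist.

**Lemma 1.** *With probability at least $1-n^{-1/4}$, the tuple $Z$ has the following property. For every $y\notin Z$, every family $T$ of at most $m/2$ entries of $Z$ splits into two parts $T_1,T_2$ such that $T_1\cup\{y\}$ and $T_2\cup\{y\}$ are affinely independent.*

The second lemma shows that only few errors need this treatment. The others have so little influence that they can be deleted directly.

**Lemma 2.** *Let $V$ be a set of size $v>s$, and let $f$ be a function from its $s$-subsets to $[0,1]$. For $U\subseteq V$ let $q(U)$ be the average of $f$ over the $s$-subsets of $U$. Assume $q(V)>0$ and put $\rho_i=q(V\setminus\{i\})/q(V)$. Then*
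$$\sum_{i\in V}(\rho_i-1)=0,\qquad\rho_i\le\frac v{v-s},\qquad\sum_{i\in V}(\rho_i-1)^2\le2\Big(\frac v{v-s}\Big)^2\ln\frac1{q(V)}.$$

Together, the lemmas let us delete a fraction $\gamma=2(\log K)/m$ of the errors and still confine $y$ to a set of size $K^{1.01}$. This contradicts the bound of $(1-\gamma)m$ bits. Section 6.2 carries out the argument.

## 4 Recovery of all errors

Theorem 1 leaves open whether $Z$ and $Z'$ differ in a small set of points. We exclude this in Section 4.1 and state the capacity result in Section 4.2. Section 4.3 compares it with earlier bounds.

### 4.1 Small differences

For disjoint sets $A,B$ of points, define the space of *dependencies*
$$D_d(A,B)=\Big\{u\in\mathbb F_2^{A\cup B}:\ \sum_xu_x\,g(x)=0\text{ for all polynomials $g$ of degree at most }d\Big\}.$$
Let $|u_A|$ and $|u_B|$ denote the weights of $u$ on $A$ and on $B$. If these weights are very different, then $u$ gives a much shorter explanation of $S_d(A)$ or $S_d(B)$. The next lemma finds such a dependency whenever there are many dependencies of one degree higher.

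**Lemma 3.** *Let $\delta=1/100$, and let $A,B$ be disjoint sets of $k\ge1$ points each. If $\big||u_A|-|u_B|\big|\le\delta k$ for all $u\in D_d(A,B)$, then $\dim D_{d+1}(A,B)<(1-\delta)k$.*

We apply this to $Z\setminus Z'$ and $Z'\setminus Z$ after dropping a constant fraction of the coordinates. Proposition 3 rules out short explanations, while the entropy of the dropped coordinates forces many dependencies.

**Proposition 4.** *For every $c>0$, $\ \mathbb P\big[0<|Z'\setminus Z|\le2^{-cr}s\big]\to0$.*

### 4.2 Capacity

Call a set $Z$ *correctable* if no other set of size at most $|Z|$ has the same syndrome. Theorem 1 and Proposition 4 yield our main result.

**Theorem 2.** *Let $r/\sqrt m\to\infty$ and $r/m\to0$. Put $K=\binom m{\le r}$ and fix $\varepsilon\in(0,1/2)$.*

1. *A uniformly random subset of $\mathbb F_2^m$ of any given size at most $(1-\varepsilon)K/m$ is correctable with probability $1-o(1)$.*
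2. *If $p\le1/2$ and $n\,h(p)\le(1-\varepsilon)K$, then the block error probability of $\mathrm{RM}(m,m-r-1)$ under maximum likelihood decoding, on the binary symmetric channel with crossover probability $p$, tends to zero.*

In terms of the rate $R=1-K/n$, the condition in the second part reads $h(p)\le(1-\varepsilon)(1-R)$. Decoding up to this bound for every $\varepsilon$ is what Abbe et al. (2015) mean by achieving capacity at high rate.

The constant cannot be improved. At most $2^K$ sets are correctable, and this is a vanishing fraction of the sets of size $\lceil(1+\varepsilon)K/m\rceil$.

### 4.3 Comparison with the reduction to erasures

Abbe et al. (2015) proved that an error pattern is determined by its syndrome in codegree $2t+1$ if it can be corrected as an erasure pattern in codegree $t$. Saptharishi et al. (2017) made this reduction efficient. Bhandari et al. (2022) showed that, for $t$ up to a small multiple of $m$, nearly $\binom m{\le t}$ random erasures can be corrected. Table 1 lists the resulting bounds.

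| Method | Errors corrected | Efficient decoder |
|---|---|---|
| Minimum distance | $2^r-1=K^{o(1)}$ | yes |
| Reduction to erasures | $(1-o(1))\binom m{\le\lfloor(r-1)/2\rfloor}=K^{1/2+o(1)}$ | yes |
| Theorem 2 | $(1-o(1))K/m$ | not known |
| Upper bound by counting | $(1+o(1))K/m$ | – |

*Table 1: Number of random errors corrected by $\mathrm{RM}(m,m-r-1)$ under Assumption 1.*

## 5 Discussion

We have determined, up to a factor $1+o(1)$, how many random errors a Reed–Muller code of codegree $\sqrt m\ll r\ll m$ corrects. In this range the code performs as well as a random linear code. Equivalently, a random subset of $\mathbb F_2^m$ is identified by its moments modulo two as soon as the moments have slightly more bits than the set.

The theorem does not cover every rate tending to one. The condition $r\gg\sqrt m$ makes the codimension $b$ of the erased subspaces small compared with $r$, which the deletion argument needs. Some lower bound on $r$ is necessary: for $r=2$, any four points lie in a three-dimensional affine subspace whose other four points have the same syndrome. The condition $r=o(m)$ makes $\log K$ negligible compared with $m$. We make no claim for $r=O(\sqrt m)$ or for $r$ proportional to $m$.

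The argument is also purely information-theoretic. It would be interesting to know whether an efficient decoder can go substantially beyond $K^{1/2+o(1)}$ errors.

## 6 Appendix

**Remark 1 (Standard results used below).** The first four can be found in Boucheron et al. (2013).

- *Pinsker.* For a random bit $w$, $\ \mathbb E\big|\mathbb P[w=1\mid Y,T]-\mathbb P[w=1\mid Y]\big|\le I(w;T\mid Y)^{1/2}$.
- *Marton.* A law $P'$ and a product law $P$ on $k$ coordinates have a coupling in which the expected number of differing coordinates is at most $(k\,\mathrm{KL}(P'\|P)/2)^{1/2}$.
- *Efron–Stein.* If $f$ is a function of independent variables and $f_i$ does not depend on the $i$-th one, then $\operatorname{Var}f\le\sum_i\mathbb E(f-f_i)^2$.
- *Han.* For exchangeable variables, $H(X_1,\dots,X_k)/k$ is nonincreasing in $k$.
- *Maclaurin.* If nonnegative numbers have mean one, then their product over a uniformly random subset of given size has expectation at most one.
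- *Edmonds (1965).* If every subfamily of a finite family of vectors has rank at least half its size, then the family splits into two linearly independent parts.

### 6.1 Proofs for Section 2

In this subsection $s$ is any admissible integer.

#### 6.1.1 Proof of Proposition 1

Choose affine coordinates $x=(x^1,x^2,x^3,x^0)\in(\mathbb F_2^b)^3\times\mathbb F_2^{m-3b}$ with $E_i=\{x^i=0\}$. Let $\Omega$ be the complement of $E$. It is partitioned into at most $2^{3b}$ *classes* according to the value of $(x^1,x^2,x^3)$.

The group $\mathrm{GL}_b^3\times\mathrm{AGL}_{m-3b}$ preserves $E$. For each $i$, it acts transitively on the affine injections from $\mathbb F_2^i$ into classes. In particular, $\alpha$ does not depend on $x\in\Omega$. All syndromes in this proof are taken modulo $W(E)$. Put
$$a=\lfloor(\log K)/50\rfloor,\qquad Q=2^a.$$

We first perturb the problem. Let $\pi_1,\pi_2,\dots$ be uniform on $\Omega$ and let $w_1,w_2,\dots$ be uniform bits, all independent of each other and of $Z$. Put $\Pi_u=(\pi_1,\dots,\pi_u)$ and $M_u=S(Z)+\sum_{i\le u}w_i\nu(\pi_i)$. Define
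$$\xi_u(x;\sigma)=\frac{\mathbb P[M_u=\sigma+\nu(x)\mid\Pi_u]}{\mathbb P[M_u=\sigma\mid\Pi_u]+\mathbb P[M_u=\sigma+\nu(x)\mid\Pi_u]},\qquad\xi_u(x)=\xi_u(x;M_u).$$
If $w$ is a fresh uniform bit, then $\xi_u(x)$ is the posterior probability of the wrong value of $w$, given $\Pi_u$ and $M_u+w\nu(x)$.

*Updating* $\sigma$ at $x$ means adding $\nu(x)$ with probability $\xi_u(x;\sigma)$. An update preserves the law of $M_u$ given $\Pi_u$.

**Lemma 4.** *There is $t\le s$ for which the following holds. Write $X=(z_1,\dots,z_s,(\pi_1,w_1),\dots,(\pi_t,w_t))$.*

*(a) Let $x\ne x'$ lie in one class, and let $\tilde M$ be the update of $M_t$ at $x$. Then $\mathbb E|\xi_t(x';\tilde M)-\xi_t(x';M_t)|\le K^{-1/9}$.*

*(b) Let $U$ be jointly distributed with $X$ and take at most $2^Q$ values. There is a copy $X'$ of $X$, coupled with $(X,U)$ and independent of $U$, such that $\mathbb E|\xi_t(x)-\xi_t'(x)|\le K^{-1/9}$. Here $\xi'_t$ is computed from $X'$, and $x$ is an independent uniform point of any fixed class.*

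*Proof.* Put
$$\iota_u=I(w_{u+1};M_{u+1}\mid\Pi_{u+1})=H(M_{u+1}\mid\Pi_{u+1})-H(M_u\mid\Pi_u)\in[0,1].$$
By the chain rule,
$$\iota_u-\iota_{u+1}=I(w_{u+1};w_{u+2}\mid M_{u+2},\Pi_{u+2})\ge0.$$
Let $\tau=\lceil s^{3/4}\rceil$. By the pigeonhole principle, some $t\le s$ satisfies
$$\iota_t-\iota_{t+\tau}\le1/\lfloor s/\tau\rfloor=K^{-1/4+o(1)}.\tag{3}$$

(a) First take $x=\pi_{t+1}$ and $x'=\pi_{t+2}$, and condition on $(M_{t+2},\Pi_{t+2})$. Then $\xi_t(x';M_t)$ is the conditional probability of the wrong value of $w_{t+2}$, given $w_{t+1}$. The update at $x$ resamples $w_{t+1}$ given $w_{t+2}$, which preserves the joint law of the two bits.

By Pinsker's inequality, $\xi_t(x';M_t)$ and $\xi_t(x';\tilde M)$ are therefore both within expected distance $(\iota_t-\iota_{t+1})^{1/2}$ of the corresponding probability without conditioning on $w_{t+1}$. So their expected distance is at most $K^{-1/8+o(1)}$.

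The points $x,x'$ are distinct and in one class with probability at least $2^{-3b-1}=K^{-o(1)}$. All such pairs are equivalent under the group, and (a) follows.

(b) The vector $X$ has at most $2s$ independent coordinates. Apply Marton's inequality to its conditional law given each value of $U$. Since $I(X;U)\le Q$, this gives a copy $X'$, independent of $U$, that differs from $X$ in at most $(sQ)^{1/2}$ coordinates on average. Let $\Delta$ record these coordinates together with their values in $X$ and in $X'$. Then
$$H(\Delta)\le Cm(sQ)^{1/2}\le K^{0.51+o(1)}.$$

Extend $X$ and $X'$ by the same fresh pairs $(\pi_i,w_i)$, $i>t$. For $u\ge t$, define $\xi_u^\Delta$ and $\iota_u^\Delta$ as above, with additional conditioning on $\Delta$. Then $\iota_u^\Delta\ge\iota_u$, and telescoping gives
$$\sum_{u=t}^{t+\tau-1}(\iota^\Delta_u-\iota_u)=I(M_t;\Delta\mid\Pi_t)-I(M_{t+\tau};\Delta\mid\Pi_{t+\tau})\le H(\Delta).$$
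The same holds for $X'$. Hence some $u\in[t,t+\tau)$ has $\iota_u^\Delta-\iota_u\le2H(\Delta)/\tau\le K^{-0.24+o(1)}$ for both copies.

Let $x=\pi_{u+1}$. Revealing $w_{t+1},\dots,w_u$ changes $\xi_u(x)$ into $\xi_t(x)$, and increases the information about $w_{u+1}$ by $\iota_t-\iota_u$. Revealing $\Delta$ instead changes $\xi_u(x)$ into $\xi_u^\Delta(x)$, and increases the information by $\iota_u^\Delta-\iota_u$. By (3) and Pinsker's inequality,
$$\mathbb E|\xi_t(x)-\xi_u^\Delta(x)|\le K^{-0.12+o(1)},$$
and likewise for $X'$.

Given $\Delta$, the sequences $\Pi_u$ and $\Pi'_u$ determine each other and $M_u+M_u'$ is constant. Therefore $\xi_u^\Delta(x)$ is the same for the two copies. Restricting $x$ to one class costs a factor of at most $2^{3b}=K^{o(1)}$, which proves (b). ∎

We now drop the index $t$. Suppose that $\alpha>K^{-1/160}$ along a subsequence. Then $\alpha\ge Q^{-1/3}$. We will show that $M$ has more entropy than its definition allows.

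**Step 1: a locally independent random set.** Given $X$, form $\mathcal R\subseteq\Omega$ by including each $x$ independently with probability $2\min\{\xi(x),1-\xi(x)\}$. Pairing $\sigma$ with $\sigma+\nu(x)$ shows that
$$\alpha':=\mathbb P[x\in\mathcal R]=\mathbb E\sum_\sigma\min\big\{\mathbb P[M=\sigma\mid\Pi],\ \mathbb P[M=\sigma+\nu(x)\mid\Pi]\big\}\ge\alpha.$$
The inequality holds because independent additive noise cannot increase total variation distance.

Let $\mu_i$ be the law of the indicator pattern of $\mathcal R$ along an affine injection of $\mathbb F_2^i$ into a class. By symmetry it does not depend on the injection. For $i\le a$, let $V_i$ be spanned by the last $i$ coordinate vectors.

Fix $i<a$ and take $y,y'$ independent and uniform in one class. Let $U$ be the pattern on $y'+V_i$. Generate the pattern on $y+V_i$ from $X$ with fresh random numbers. Except with probability $2^{i+3b-m}$ the two cosets are distinct, and then the two patterns have joint law $\mu_{i+1}$.

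Now generate the pattern on $y+V_i$ from the copy $X'$ of Lemma 4(b), using the same random numbers. It changes with probability at most $2\cdot2^iK^{-1/9}$, and it becomes independent of $U$. Hence
$$d_{\mathrm{TV}}(\mu_{i+1},\mu_i\otimes\mu_i)\le2QK^{-1/9}.$$
By induction, $\mu_a$ is within distance $2Q^2K^{-1/9}=o(1)$ of the law of $Q$ independent Bernoulli variables with mean $\alpha'$.

Call a coset $F\subseteq\Omega$ of $V_a$ *full* if no nonzero polynomial function of degree at most $a/10$ on $F$ vanishes on $\mathcal R\cap F$. Since $h(1/10)<0.47$, there are at most $2^{Q^{0.47}}$ such functions. Each is nonzero at $Q^{0.9}$ points or more. Thus
$$\mathbb P[F\text{ is not full}]\le2^{Q^{0.47}}\exp(-Q^{0.9-1/3})+o(1)=o(1).\tag{4}$$

**Step 2: approximate invariance.** Fix such a coset $F$ and update $M$ at its $Q$ points in turn. The law of $(\Pi,M)$ is the same after every update. By Lemma 4(a), the probability used in the update at $x$ differs from $\xi(x)$ by at most $QK^{-1/9}$ on average. So, except with probability $Q^2K^{-1/9}$, the outcome can be coupled to equal
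$$M^*=M+\sum_{x\in F}\eta_x\nu(x),$$
where, given $X$, the $\eta_x$ are independent Bernoulli variables with means $\xi(x)$. The laws of $(\Pi,M^*)$ and $(\Pi,M)$ are therefore at distance $o(1)$.

We may generate $\eta_x$ as a uniform bit if $x\in\mathcal R$, and as $\mathbf 1\{\xi(x)>1/2\}$ otherwise.

Let $W'\subseteq G$ consist of the vectors supported on monomials that contain more than $a/10$ of the last $a$ variables. A uniformly chosen monomial contains at most $ar/m$ of these variables on average, so $\dim W'\le10rK/m$. The remaining monomials have degree at most $a/10$ on $F$. Hence, if $F$ is full, the vectors $\nu(x)$ with $x\in\mathcal R\cap F$ span all $\nu(x)$ with $x\in F$, modulo $W'$. In that case the law of $M^*$ modulo $W'$, given $(X,\mathcal R)$, is invariant under adding any $\nu(x)$ with $x\in F$.

Write $\bar M$ for $M$ modulo $W(E)+W'$. By (4) we obtain, uniformly in $x\in\Omega$,
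$$d_{\mathrm{TV}}\big((\Pi,\bar M),(\Pi,\bar M+\nu(x))\big)=o(1).\tag{5}$$

**Step 3: entropy.** Take $K$ points whose vectors $\nu(x)$ form a basis of $G$. Every translate of these points has the same property, and some translate has at least $(1-3\cdot2^{-b})K$ points in $\Omega$. By (2), we can thus find $(1-\varepsilon/4-o(1))K$ points of $\Omega$ whose vectors are independent modulo $W(E)+W'$. Complete these vectors to a basis of the quotient.

Consider the coordinate of $\bar M$ that belongs to one of the chosen points. By (5) and the inequality $h(p)\ge2\min\{p,1-p\}$, it has entropy $1-o(1)$ given $\Pi$ and all other coordinates. The chain rule gives
$$H(\bar M\mid\Pi)\ge(1-\varepsilon/4-o(1))K.$$
But $H(\bar M\mid\Pi)\le sm+t\le(1-\varepsilon/2+o(1))K$, a contradiction. ∎

#### 6.1.2 Proof of Proposition 2

Write $x=z_1$, $Y=S(Z)$ and $N=Y+\nu(x)$, so that $N$ is independent of $x$. Let $\mathcal M$ be the event $x\notin E_e\cup\mathcal L_e(Y)$.

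Take a third independent uniform affine map $e_3$. Put $E=E_e\cup E_3$ and $\zeta(y)=2^b\mathbf 1\{y\in E_3\}-1$. The variables $\zeta(y)$ are pairwise independent, with mean zero and variance at most $2^b$.

If the three maps are transversal, let $P_k$ be the law in $G/W(E)$ of the syndrome of $k$ uniform points. Define
$$\Phi(\sigma)=-\log P_s(\sigma)-H(P_s).$$
If they are not transversal, put $\Phi=0$.

**Second moments.** Fix transversal maps and let $\Lambda=\log\big(P_{s-1}(N)/P_s(Y)\big)$. Since $P_s(Y)\ge P_{s-1}(N)/n$, we have $\Lambda\le m$. Summing over the values of $N$ gives $\mathbb E2^{-\Lambda}\le1$. Hence $\mathbb E\Lambda^2\le Cm^2$.

Moreover $P_{s-1}\le2^bP_s$, because a uniform point lies in $E_3$ with probability $2^{-b}$. The Efron–Stein inequality now gives
$$\mathbb E\Phi(Y)^2\le Csm^2,\qquad\mathbb E\Phi(N)^2\le C2^bsm^2.\tag{6}$$

**An upper bound.** Let $J=\Phi(Y)-\Phi(N)$. If $x\in E_3$ then $J=0$, and otherwise $\zeta(x)=-1$. So $J=-\zeta(x)J$, and
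$$\mathbb E[J\mathbf 1_{\mathcal M}]=-\mathbb E[\Phi(Y)\zeta(x)\mathbf 1_{\mathcal M}]+\mathbb E[\Phi(N)\zeta(x)\mathbf 1_{\mathcal M}].$$

In the first term, condition on the three maps and on $Y$ modulo $W(E_e)$. This determines $\Phi(Y)$. The conditional mean of $\zeta(x)\mathbf 1_{\mathcal M}$ is $\sum_y\mu(y)\zeta(y)$, where $\mu$ is the posterior of $x$ restricted to the complement of $E_e\cup\mathcal L_e(Y)$. The weights $\mu(y)$ are less than $1/(sL)$ and do not depend on $e_3$. The sum therefore has second moment at most $2^b/(sL)$.

In the second term, condition on the maps and on $N$. The weights are now at most $1/n$. By (6) and the Cauchy–Schwarz inequality,
$$\mathbb E[J\mathbf 1_{\mathcal M}]\le Cm(2^b/L)^{1/2}+Cm2^b(s/n)^{1/2}.\tag{7}$$

**A lower bound.** Fix transversal maps and $x\notin E$. We use $(1-J)_+\le2\cdot2^{-J/2}$, then $P_{s-1}\le2^bP_s$, then the Cauchy–Schwarz inequality and Proposition 1:
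$$\mathbb E(1-J)_+\le2^{b+1}\sum_\sigma\sqrt{P_s(\sigma)P_s(\sigma+\nu(x))}\le2^{b+1}\sqrt{2\alpha}\le K^{-1/320+o(1)}.$$
On the rest of $\mathcal M$ we have $J=0$. Since $e_3$ is independent of $(e,Z)$,
$$\mathbb E[J\mathbf 1_{\mathcal M}]\ge(1-2^{-b})\,\mathbb P[\mathcal M]-2^{3b-m}-K^{-1/320+o(1)}.$$
Comparing this with (7) and using $K=n^{o(1)}$ proves the proposition. ∎

#### 6.1.3 Proof of Proposition 3

Write $H_k=H(S(z_1,\dots,z_k))$. Then $H_k-H_{k-1}=I(z_1;S(z_1,\dots,z_k))$, which is nonincreasing in $k$ by data processing. It suffices to show that this increment is $m-o(m)$ at $s=\lfloor K/(2m)\rfloor$.

Apply Proposition 2 with $L=K$, and note that $\mathbb P[z_1\in E_e]\le2^{1-b}=o(1)$. With probability $1-o(1)$, the point $z_1$ lies in a set of size at most $K^2$ that is determined by $(e,S(Z))$. As $e$ is independent of $Z$,
$$H(z_1\mid S(Z))\le1+2\log K+o(m)=o(m).$$
∎

### 6.2 Proofs for Section 3

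#### 6.2.1 Proof of Lemma 1

Let $2\le i\le m/2$, and suppose that $i$ given entries span an affine space of dimension less than $i/2$. Then at least $\lfloor i/2\rfloor\ge i/3$ of them lie in the affine span of the preceding ones. Each such event has conditional probability at most $2^i/n\le n^{-1/2}$. The probability that such entries exist is therefore at most
$$\sum_{i\ge2}(2sn^{-1/6})^i\le n^{-1/4}.$$
If they do not exist and $y\notin Z$, then every subfamily of $(z+y)_{z\in T}$ has rank at least half its size. Edmonds' theorem gives the splitting. ∎

#### 6.2.2 Proof of Lemma 2

Draw an $s$-subset of $V$ with probability proportional to $f$, and let $I$ be its complement. Then $\mathbb P[i\in I]=(1-s/v)\rho_i$. Since $|I|=v-s$, the first two claims follow.

The law of $I$ has density at most $1/q(V)$ with respect to the uniform law on $(v-s)$-subsets. The variational formula for relative entropy and Maclaurin's inequality give
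$$\ln\frac1{q(V)}\ge\mathbb E\sum_{i\in I}\ln\rho_i-\ln\mathbb E_{\mathrm{unif}}\prod_{i\in I}\rho_i\ge\Big(1-\frac sv\Big)\sum_{i\in V}(\rho_i\ln\rho_i-\rho_i+1).$$
For $0\le\rho\le v/(v-s)$ we have $\rho\ln\rho-\rho+1\ge\frac12(1-s/v)(\rho-1)^2$. This gives the third claim. ∎

#### 6.2.3 Proof of Theorem 1

Suppose that the theorem fails. Then, along a subsequence,
$$\theta_0:=\mathbb E|Z'\setminus Z|/s=2^{-o(r)}=K^{-o(1)}.$$
Put
$$j=\Big\lfloor\frac{\log K}{1000\,b}\Big\rfloor,\qquad\gamma=\frac{2\log K}m.$$
By (1), $j$ is of order $(r^2/m)\log(m/r)$, and $1/\gamma\le m/r$. Assumption 1 therefore gives
$$j\to\infty,\qquad j=o(r),\qquad\gamma\to0,\qquad2^{-j}=o(\gamma),\qquad\gamma/j=O(1/r).\tag{8}$$

Since $Z'$ has the same law and the same syndrome as $Z$, every $g\ge0$ satisfies
$$\frac1s\,\mathbb E\sum_y\mathbb P[y\in Z'\mid Z]\;g(S(Z),y)\le\mathbb E\,g(S(Z),z_1).\tag{9}$$

**Step 1: good pairs.** Use the lists with $L=K^{1/200}$, and put $\lambda(\sigma,y)=\mathbb P_e[y\in\mathcal L_e(\sigma)]$. Then $\sum_y\lambda(\sigma,y)\le sL$ for every $\sigma$.

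Call $(Z,y)$ *good* if $Z$ has the property in Lemma 1, $y\notin Z$, and
$$\mathbb P_e[y\notin E_e\cup\mathcal L_e(S(Z))]\le2^{-jb-3}.$$
Define
$$f(Z,y)=\mathbb P[y\in Z'\mid Z]\,\mathbf 1\{(Z,y)\text{ is good}\},\qquad\theta=\frac1s\,\mathbb E\sum_yf(Z,y).$$
The function $f$ takes values in $[0,1]$, is symmetric in the entries of $Z$, and is invariant under simultaneous translation of $Z$ and $y$. By Lemma 1, (9), Proposition 2 and Markov's inequality,
$$\theta_0-\theta\le n^{-1/4}+2^{jb+3}K^{-1/400+o(1)}\le K^{-1/1000}.$$
So $\theta=2^{-o(r)}$ as well.

Let $(Z,y)$ be good, and let $T$ consist of at most $j$ entries of $Z$. Split $T$ as in Lemma 1. A uniform affine map takes independent uniform values at affinely independent points. So with probability at least $2^{-jb}/4$ we have $T_1\subseteq E_1$, $T_2\subseteq E_2$ and $y\notin E_e$. On this event $\mathcal L_e(S(Z\setminus T))=\mathcal L_e(S(Z))$, and goodness gives $\lambda(S(Z\setminus T),y)\ge2^{-jb-3}$. Consequently, for all pairs $(Z,y)$ and all such $T$,
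$$\lambda(S(Z\setminus T),y)\ge2^{-jb-3}f(Z,y).\tag{10}$$

**Step 2: adding errors.** Let $\mathbb Q$ be the law that gives $(Z,y)$ the mass $n^{-s}f(Z,y)/(\theta s)$. By translation invariance, $y$ is uniform under $\mathbb Q$.

Put $s^*=\lfloor(1-\varepsilon/2)K/m\rfloor$. Append $s^*-s$ independent uniform points to $Z$ and shuffle the entries. Call the result $Z^*$. For a set $V$ of indices, let $q(V)$ be the average of $f(\cdot,y)$ over the $s$-subtuples of $Z^*$ with indices in $V$. Let $V_0$ be the set of all indices. Then $(Z^*,y)$ has mass
$$n^{-s^*}q(V_0)/(\theta s).\tag{11}$$

We claim that $q(V_0)$ is rarely small. Consider the lists for $s^*$ errors with $L^*=m^62^b/\theta^2$. Let $\mathcal L^*$ be the set of points that lie on the list of $S(Z^*)$ for at least a quarter of all $e$. Then $|\mathcal L^*|\le4s^*L^*$. A point outside $\mathcal L^*$ is neither erased nor listed for at least half of all $e$.

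By (9), the law of $(S(Z^*),y)$ under $\mathbb Q$ is at most $1/\theta$ times the law of $(S(z_1,\dots,z_{s^*}),z_1)$. Proposition 2 gives
$$\mathbb Q[y\notin\mathcal L^*]\le\frac2\theta\Big(\frac{C\theta}{m^2}+K^{-1/400}\Big)=O(m^{-2}).$$

Put $d=\max\{j,\ \ln(m^2L^*/\theta)\}$. By (1) and (8), $d=o(r)$. By (11), the event that $y\in\mathcal L^*$ and $q(V_0)<e^{-d}$ has probability at most $4s^*L^*e^{-d}/(\theta s)=O(m^{-2})$. Hence
$$\mathbb Q[q(V_0)<e^{-d}]=o(\gamma).\tag{12}$$

**Step 3: deleting errors.** Choose a sequence of $\ell=\lceil\gamma s^*\rceil$ distinct indices uniformly at random, independently of $(Z^*,y)$. Let $Z^\circ$ consist of the other entries of $Z^*$.

Fix $(Z^*,y)$ with $q(V_0)\ge e^{-d}$. Start with $V=V_0$ and $T=\emptyset$, and visit the chosen indices in order. At index $i$, let $\rho_i=q(V\setminus\{i\})/q(V)$.

- If $\rho_i\ge1/2$, delete $i$ from $V$.
- Otherwise keep $i$ in $V$ and add it to $T$.

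Stop and declare failure as soon as $q(V)<e^{-2d}$ or $|T|>j$.

Throughout the process $|V|-s\ge\varepsilon|V|/4$. Until it stops, Lemma 2 therefore gives $\rho_i\le C$ and $\sum_{i\in V}(\rho_i-1)^2\le Cd$. The next index is uniform on $V\setminus T$, which has at least $s^*/2$ elements.

In particular, the next index joins $T$ with conditional probability at most $Cd/s^*$. By (8) we have $\gamma d/j=o(1)$. So the probability of failing through $|T|>j$ is at most
$$\binom\ell{j+1}\Big(\frac{Cd}{s^*}\Big)^{j+1}\le\Big(\frac{C\gamma d}j\Big)^{j+1}\le2^{-j}=o(\gamma).$$

Now consider the increment $-\mathbf 1\{\rho_i\ge1/2\}\ln\rho_i$ of $\ln(1/q(V))$. For $\rho\ge1/2$ we have $-\ln\rho\le(1-\rho)+(1-\rho)^2$ and $(\ln\rho)^2\le4(1-\rho)^2$. Since $\sum_{i\in V}(1-\rho_i)=0$,
$$\sum_{i\in V\setminus T,\ \rho_i\ge1/2}(1-\rho_i)\le\sum_{i\in T}(\rho_i-1)\le Cj\le Cd.$$
The conditional mean and second moment of each increment are thus at most $Cd/s^*$.

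Over $\ell$ steps, the conditional means add up to at most $C\gamma d\le d/2$, and the martingale part has variance at most $C\gamma d$. By Kolmogorov's maximal inequality, the probability of failing through $q(V)<e^{-2d}$ is at most $C\gamma/d=o(\gamma)$.

Together with (12), this shows that the process ends with $q(V)\ge e^{-2d}$ and $|T|\le j$, with probability $1-o(\gamma)$. At that point $V\setminus T$ is the index set of $Z^\circ$.

**Step 4: the contradiction.** Define
$$\Gamma(Z^\circ,y)=\sum_{i=0}^j\ \operatorname*{avg}_{A}\ \lambda(S(A),y),$$
where the $i$-th average runs over the $(s-i)$-subtuples $A$ of $Z^\circ$. Then $\sum_y\Gamma(Z^\circ,y)\le(j+1)sL$.

Take a uniform $s$-subset of $V$ and condition on its meeting $T$ in $i$ indices. Its remaining part is then a uniform $(s-i)$-subset of $V\setminus T$. So (10) gives
$$\Gamma(Z^\circ,y)\ge2^{-jb-3}q(V)\ge2^{-jb-3}e^{-2d}$$
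whenever the process succeeds. With probability $1-o(\gamma)$, the point $y$ therefore lies in a set that depends only on $Z^\circ$ and has size at most
$$(j+1)sL\,2^{jb+3}e^{2d}\le K^{1.01}.$$

Let $\mathrm{KL}^\circ$ be the relative entropy of the law of $(Z^\circ,y)$ under $\mathbb Q$ with respect to the uniform law. Applying data processing to the event just described gives
$$\mathrm{KL}^\circ\ge(1-o(\gamma))(m-1.01\log K)-1\ge m-(1.01+o(1))\log K.$$

On the other hand, by (11) the relative entropy of $(Z^*,y)$ with respect to the uniform law is at most $\log(n/(\theta s))\le m$. The point $y$ is uniform, and the entries of $Z^*$ are exchangeable given $y$. Han's inequality gives
$$\mathrm{KL}^\circ\le(1-\ell/s^*)\,m\le m-2\log K.$$
The two bounds are incompatible. ∎

### 6.3 Proofs for Section 4

#### 6.3.1 Proof of Lemma 3

Write $D=D_d(A,B)$ and $D'=D_{d+1}(A,B)\subseteq D$. Suppose that $\dim D'\ge(1-\delta)k$.

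The average weight in a binary linear space is half the size of its support. For every subspace of $D$, the supports on $A$ and on $B$ therefore differ in size by at most $2\delta k$.

Apply this to the kernel of the projection $D\to\mathbb F_2^A$. Its support $B_0\subseteq B$ has size at most $2\delta k$, so its dimension is at most $2\delta k$. The projection of $D'$ to $\mathbb F_2^A$ thus has dimension at least $(1-3\delta)k$. It follows that the support of $D'$ on $B$ has size at least $(1-5\delta)k$. Let $B_1$ be this support with $B_0$ removed. Then $|B_1|\ge(1-7\delta)k$.

Choose $I\subseteq A$ such that the projection of $D$ to $\mathbb F_2^A$ maps bijectively onto $\mathbb F_2^I$. Then $|A\setminus I|\le3\delta k$. For each $y\in B_1$ there is a nonempty set $I_y\subseteq I$ with
$$u_y=\sum_{x\in I_y}u_x\qquad\text{for all }u\in D.$$

Suppose that $I_y=\{x\}$. Take $u\in D'$ with $u_y=1$, and an affine function $g$ with $g(y)=1$ and $g(x)=0$. The pointwise product $gu$ lies in $D$, equals one at $y$ and vanishes at $x$. This is impossible, so $|I_y|\ge2$ for all $y\in B_1$.

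Finally, choose a random $u\in D$ whose coordinates on $I$ are independent and equal to one with probability $1/4$. Then $\mathbb P[u_y=1]=(1-2^{-|I_y|})/2\ge3/8$ for $y\in B_1$. Hence
$$\mathbb E|u_B|-\mathbb E|u_A|\ge\tfrac38(1-7\delta)k-\big(\tfrac14+3\delta\big)k>\delta k,$$
contrary to the hypothesis. ∎

#### 6.3.2 Proof of Proposition 4

Suppose that the probability is at least $c_0>0$ along a subsequence. Each of $Z$ and $Z'$ has distinct entries with probability $1-o(1)$. So there is $1\le k\le2^{-cr}s$ for which the event
$$\{Z\text{ and }Z'\text{ have distinct entries and }|Z'\setminus Z|=k\}$$
has probability at least $c_0/(2s)$. We condition on this event.

Let $A$ and $B$ be the $k\times m$ matrices whose rows are the points of $Z\setminus Z'$ and $Z'\setminus Z$, in random order. Then $S(A)=S(B)$. The law of $(A,B)$ is invariant under exchanging $A$ and $B$, and under applying the same element of $\mathrm{GL}_m$ to all rows. Every value of $A$ has probability at most $(2s/c_0)(s/n)^k$. Therefore
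$$H(A)\ge km-o(km).\tag{13}$$

Fix $\kappa\in(0,1/4)$ with $1-2\kappa>2^{-c}$, and put $m'=\lfloor(1-\kappa)m\rfloor$. Let $\bar A$ and $\bar B$ consist of the first $m'$ columns of $A$ and $B$. Since $\binom{m'}{\le r-2}\ge(1-2\kappa)^rK/(2m^2)$ and $\log m=o(r)$, we have
$$k\le\frac1{2m'}\binom{m'}{\le r-2}.$$
The pair $(m',r-2)$ satisfies Assumption 1. So Proposition 3 applies to $k$ uniform points of $\mathbb F_2^{m'}$ and the syndrome $S_{r-2}$.

**Step 1: the projected syndromes have almost full entropy.** We claim that
$$H(S_{r-2}(\bar A))=H(S_{r-2}(\bar B))\ge km'-o(km).\tag{14}$$

Consider the conditional law of the row $A_i$ given the preceding rows. Call an atom *heavy* if its mass exceeds $2^{-(1-\kappa/2)m}$, and let $p_i$ be the expected total mass of the heavy atoms. Then $H(A_i\mid A_{<i})\le1+m-p_i\kappa m/2$. By (13), $\sum_ip_i=o(k)$.

Let $\phi:\mathbb F_2^m\to\mathbb F_2^{m'}$ be an independent uniform linear map. Let $\mu$ be the conditional law of $A_i$ with its heavy atoms removed. Distinct points collide under $\phi$ with probability $2^{-m'}$. By the Cauchy–Schwarz inequality, the expected $\ell_1$-distance between the image of $\mu$ and the uniform measure of the same mass is at most
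$$\Big(2^{m'}\sum_x\mu(x)^2\Big)^{1/2}\le2^{-\kappa m/4}.$$

Given $\phi$, we can therefore couple $\phi(A_1),\dots,\phi(A_k)$, one after the other, with independent uniform points $U_1,\dots,U_k$. The expected number of disagreements is at most $\sum_i(p_i+2^{-\kappa m/4})=o(k)$.

Recording the disagreements takes $o(km)$ bits of entropy. Proposition 3 then gives $H(S_{r-2}(\phi A)\mid\phi)\ge km'-o(km)$. The map $\phi$ is surjective with probability $1-o(1)$, and for each surjective $\phi$ the matrix $\phi A$ has the law of $\bar A$. This proves (14).

**Step 2: there are few dependencies.** By linear invariance, two given rows of $(A,B)$ agree in their first $m'$ coordinates with probability at most $2^{-m'}$. So the $2k$ rows of $\bar A$ and $\bar B$ are distinct with probability $1-o(1)$. In all cases we define $D_d=D_d(\bar A,\bar B)$ with coordinates indexed by the $2k$ rows.

Let $\delta=1/100$. Let $\beta$ be the probability that $S_{r-2}(\bar A)$ is also the syndrome of at most $(1-\delta)k$ points. Counting such syndromes gives
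$$H(S_{r-2}(\bar A))\le1+\log(k+1)+(1-\delta\beta)km'.$$
By (14), $\beta=o(1)$. The same holds for $\bar B$.

A vector $u\in D_{r-2}$ expresses $S_{r-2}(\bar A)$ as the syndrome of $k-|u_A|+|u_B|$ points, and $S_{r-2}(\bar B)$ as the syndrome of $k-|u_B|+|u_A|$ points. So the hypothesis of Lemma 3 holds for $d=r-2$ with probability $1-o(1)$. As $\dim D_{r-1}\le2k$ always,
$$\mathbb E\dim D_{r-1}\le(1-\delta+o(1))k.\tag{15}$$

**Step 3: there are many dependencies.** The matrix $\bar A$ determines $S_{r-2}(\bar B)=S_{r-2}(\bar A)$. By (14),
$$H(\bar B\mid\bar A)\le H(\bar B)-H(S_{r-2}(\bar B))=o(km).$$
Hence $H(\bar A,\bar B)\le km'+o(km)$.

Now stack $A$ on top of $B$ and consider column $i>m'$. For every polynomial $g$ of degree at most $r-1$ in the first $m'$ variables, the sum of $x_ig(x)$ over all $2k$ rows vanishes, because $S(A)=S(B)$. The column therefore lies in $D_{r-1}$, a space determined by $(\bar A,\bar B)$. With (13) we get
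$$km-o(km)\le H(A,B)\le km'+o(km)+(m-m')\,\mathbb E\dim D_{r-1}.$$
Since $m-m'\ge\kappa m$, this gives $\mathbb E\dim D_{r-1}\ge k-o(k)$, which contradicts (15). ∎

#### 6.3.3 Proof of Theorem 2

By Theorem 1 and Markov's inequality, $|Z'\setminus Z|\le2^{-cr/2}s$ with probability $1-o(1)$. By Proposition 4, it follows that with probability $1-o(1)$ the entries of $Z$ are distinct and $Z'$ is a rearrangement of $Z$.

Suppose that $Z$ has distinct entries but is not correctable. Let $Z_1\ne Z$ be a set of size at most $s$ with the same syndrome. The constant monomial shows that $s-|Z_1|=2i$ is even. Adding $i$ new points to $Z_1$, each of them twice, produces
$$\binom{n-|Z_1|}i\frac{s!}{2^i}\ge s!$$
tuples with syndrome $S(Z)$. None of them is among the $s!$ rearrangements of $Z$. Given such a $Z$, the tuple $Z'$ therefore fails to be a rearrangement with probability at least $1/2$. Hence a uniform set of size $s$ is correctable with probability $1-o(1)$.

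Subsets of correctable sets are correctable. Indeed, let $Z_0\subseteq Z$, and let $Z_1\ne Z_0$ satisfy $S(Z_1)=S(Z_0)$ and $|Z_1|\le|Z_0|$. Then $(Z\setminus Z_0)\,\triangle\,Z_1$ differs from $Z$, has the same syndrome and is no larger. This proves the first part, uniformly over all sizes up to $s$.

For the second part, $p\le h(p)\le K/n$ gives $h(p)\ge p\log(1/p)\ge p(m-\log K)$. By (1), $pn\le(1-\varepsilon+o(1))K/m$. The channel thus makes at most $(1-\varepsilon/2)K/m$ errors with probability $1-o(1)$. Given their number, the errors form a uniform set. By the first part with $\varepsilon/2$ in place of $\varepsilon$, this set is correctable with probability $1-o(1)$. In that case the transmitted codeword is the unique codeword nearest to the received word. ∎
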